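# OPTIMAL PHYLOGENY RECONSTRUCTION BELOW, AT AND ABOVE THE PHASE TRANSITION

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to constant factors, the sequence length needed to reconstruct a binary phylogeny on $n$ taxa under the CFN model, when the edge lengths are arbitrary real numbers in $[f,g]$. Let $\lambda_0=\log(2)/4$ be the Ising model phase transition. For fixed $g$ and failure probability $1/n$, the required length has order $f^{-2}\log n$ if $g<\lambda_0$, order $f^{-2}\log^3 n$ if $g=\lambda_0$, and order $f^{-2}n^{2(g/\lambda_0-1)}\log n$ if $g>\lambda_0$. These are three cases of one formula, which holds uniformly across the transition.

The upper bound is attained by an algorithm that runs in $O(n^2N)$ time on sequences of length $N$, and that returns a correct sub-forest when some edges are too long. Below the transition, for fixed $f$ and $g$, this lowers the $O(n^3)$ running time of Mihaescu, Hill and Rao to $O(n^2\log n)$. The proof does not use discretized edge lengths.

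## 1. Introduction

A phylogeny is a binary tree whose leaves are labeled by a set $X$ of $n$ present-day taxa. Genetic sequences of length $N$ evolve along its edges, and the task is to recover the tree from the sequences at the leaves. Short edges are hard to detect because they carry few mutations. Deep edges are hard to detect because later mutations mask them. We ask how large $N$ must be under the two-state Cavender–Farris–Neyman (CFN) model when all edge lengths lie between $f$ and $g$.

For fixed $f$ and $g$, polynomial length always suffices [6]. Steel [18] conjectured that $O(f^{-2}\log n)$ sites suffice when $g<\lambda_0=\log(2)/4$, the range in which arbitrarily deep ancestral sequences can be learned with non-vanishing accuracy. Mossel [11] proved this for balanced trees, and Daskalakis, Mossel and Roch [5] treated general trees. Mihaescu, Hill and Rao [10] gave a much faster algorithm, which merges the components of a forest in the manner of a minimum spanning tree algorithm. Their main result (Theorems 4.5 and 4.6 of [10]) is reconstruction from $O(\log n)$ sites in time $O(n^3+n^2N)$, for edge lengths bounded away from $0$ and $\lambda_0$. This is the result we improve.

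On general trees these methods share a difficulty: the same sites are used to choose subtrees and then to run tests on them. The journal version of [5] needs all edge lengths to be multiples of a constant $\Delta$, and its bound has $\min(f,\Delta)^{-2}$ in place of $f^{-2}$. The preprint [10] states no such hypothesis, but its union bound treats subtrees chosen from the data as if they were fixed in advance. Roch and Sly [17], who analyze maximum likelihood with discretized lengths, list the journal version of [10] together with [1, 5, 16] as requiring discretization. Mossel, Roch and Sly [13] avoid it for more general models, on balanced trees and with $O(\log^2 n)$ sites.

Less is known for $g\ge\lambda_0$. Put $\gamma=g/\lambda_0-1$. For $\gamma>0$, Mossel [11] proved a lower bound $n^{\gamma-o(1)}$ and, for balanced trees, an upper bound $n^{4\gamma+o(1)}$. Ganesh and Zhang [8] obtain an unspecified power of $\log n$ for discretized lengths up to the threshold, in a model that allows insertions and deletions. We know of no earlier determination of the order at $g=\lambda_0$, or of the exponent for $g>\lambda_0$.

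We show that one quantity governs all three regimes:
$$V=\sum_{j=0}^{\lceil\log_2 n\rceil}e^{4j(g-\lambda_0)}.$$
The contributions are as follows.

- **Upper bound.** For every bounded $g$, every topology and arbitrary real edge lengths, $O(f^{-2}V^2\log(n/\xi))$ sites suffice for failure probability $\xi$.
- **Lower bound.** This order is necessary if $g\le\lambda_0$ or $\xi\le1/n$. In the remaining case it is necessary up to a factor $\log n$. So the critical order is $f^{-2}\log^3n$, and the exponent above the transition is exactly $2\gamma$.
- **Running time.** The algorithm takes $O(n^2N)$ time and does not need to know $f$. If some edges are longer than $g$, it still returns a correct forest, containing every clade whose edges are at most $g$.

The scheme of repeatedly joining the two closest components of a forest comes from [10], and the use of learned ancestral sequences comes from [11]. We add three ingredients. A cubic learning rule achieves the best possible order of accuracy without knowing the edge lengths (Section 3). A merging rule that consults only the two components concerned makes it legitimate to reuse the sites (Section 5). Finally, a score locates the connection between two components using only pairs of sequences learned on disjoint clades (Section 6).

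## 2. Background on phylogeny reconstruction

Let $T$ be an unrooted binary tree with leaf set $X=\{1,\dots,n\}$, where $n\ge4$, and with edge lengths $L(e)$. Put $\theta_e=e^{-2L(e)}$, and let $\theta_{uv}$ be the product of the $\theta_e$ along the path from $u$ to $v$.

In the CFN model each vertex $v$ carries a sequence $\chi(v)\in\{\pm1\}^N$. One vertex receives a uniformly random sequence. Across an edge $e=(u,v)$ we have $\chi(v)=\chi(u)\eta_e$, with products taken site by site. The entries of the $\eta_e$ are independent signs, and those of $\eta_e$ have mean $\theta_e$. Only the sequences at the leaves are observed.

A *clade* is one of the two trees obtained by deleting an edge of $T$, rooted at its endpoint of that edge. There are fewer than $4n$ clades. For $A\subset X$, the *span* of $A$ is the smallest subtree of $T$ containing $A$. An *exit* of $A$ is a vertex of its span that is incident to an edge outside the span.

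For $Y,Z\in\mathbb R^N$ and a vertex $v$, write
$$\langle Y,Z\rangle=\frac1N\sum_iY_iZ_i,\qquad \|Y\|^2=\langle Y,Y\rangle,\qquad [Y,Z]=|\langle Y,Z\rangle|,\qquad r(Y,v)=[Y,\chi(v)].$$
We write $x=ye^{\pm c}$ to mean $ye^{-c}\le x\le ye^c$.

Fix $g>0$ and $0<f\le\min(g,1)$. Define
$$\theta=e^{-2g},\qquad \kappa=\frac1{2\theta^2}=e^{4(g-\lambda_0)},\qquad V_h=\sum_{j=0}^h\kappa^j,\qquad H=\lceil\log_2n\rceil,\qquad V=V_H.$$
The algorithm uses the three parameters
$$t=\theta^2,\qquad w=\min(\theta,2^{-1/2}),\qquad \rho=\frac{t^2}{100}\sqrt{\frac wV}.$$
Note that $\rho\le w<1$. The analysis also uses
$$\epsilon=f/20,\qquad \delta=\epsilon\rho^2.$$

We need two known inequalities. The first is Bernstein's: if $N$ i.i.d. variables have variance at most $v$ and stay within $b$ of their mean, then their average exceeds that mean by $s$ with probability at most $\exp(-Ns^2/(2v+2bs/3))$. The second is a bound on permanents, stated here in probabilistic form.

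**Theorem 2.1** (Carlen, Lieb and Loss [2]). *If $\pi$ is a uniformly random permutation of $\{1,\dots,N\}$ and $F_i(j)\ge0$ for all $i,j$, then*
$$\mathbb E\prod_{i=1}^NF_i(\pi(i))\le\prod_{i=1}^N\Big(\frac1N\sum_{j=1}^NF_i(j)^2\Big)^{1/2}.$$

## 3. Learning ancestral characters

The recursive majority of [11] needs no edge lengths, but its analysis requires slack in the bound on them. Other estimators that tolerate inexact lengths are studied in [4, 13]. We use a polynomial imitation of the belief propagation rule $(a+b)/(1+ab)$, namely
$$\Phi(a,b)=w\,(a+b)\Big(1-\frac{ab}3\Big).$$
The map $\Phi$ is odd. On $[-1,1]^2$ it is nondecreasing in each variable, since $\partial_a\Phi=w(1-2ab/3-b^2/3)\ge0$. As $\Phi(1,1)=4w/3<1$, it maps $[-1,1]^2$ into $[-1,1]$.

**Definition 3.1.** *Given a rooted binary tree on a set of taxa, put $Z_\ell=w\chi(\ell)$ at each leaf $\ell$. At a node $v$ with children $a,b$, put $Z_v=\Phi(Z_a,Z_b)$, site by site. If $Z$ is the value at the root, the* learned sequence *of the tree is $Z/\max(\|Z\|,\rho)$.*

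The learned sequence of a single leaf $\ell$ is $\chi(\ell)$. Every learned sequence $Y$, whether or not its tree is correct, satisfies
$$\|Y\|\le1,\qquad \max_i|Y_i|\le1/\rho.\tag{1}$$

**Theorem 3.2.** *Let $K$ be a clade with root $v$ whose edges have length at most $g$. At a single site, let $m_v=\mathbb E[Z_v\chi(v)]$ and $\nu_v=\mathbb E[Z_v^2]$. Then*
$$\nu_v\le3w\,m_v\qquad\text{and}\qquad m_v\ge\frac w{2V}.$$

**Proof of Theorem 3.2:** We prove the first inequality by induction. At a leaf, $m_v=w$ and $\nu_v=w^2$.

Let $v$ have children $a,b$. By symmetry we may condition on $\chi(v)=1$. Then $Z_a$ and $Z_b$ are independent, with means $x=\theta_{va}m_a$ and $y=\theta_{vb}m_b$. Put $\alpha=\nu_a/3$ and $\alpha'=\nu_b/3$. Since $\theta_{va},\theta_{vb}\ge w$, the induction hypothesis gives
$$0\le\alpha\le\min(x,\tfrac13),\qquad 0\le\alpha'\le\min(y,\tfrac13),\qquad x,y\le1.\tag{2}$$

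The conditional third moments of $Z_a$ and $Z_b$ are nonnegative. Indeed, let each edge $e$ copy the state of its parent with probability $\theta_e$ and draw a fresh uniform sign otherwise. This couples the process started from $+1$ so that it dominates the process started from $-1$. Now $Z_a^3$ and $Z_b^3$ are odd nondecreasing functions of the leaf states, and the claim follows.

Taking expectations in the definition of $\Phi$ gives
$$m_v=w(x+y-\alpha y-\alpha'x).\tag{3}$$
Since $(Z_a+Z_b)^2\le4$, we also have
$$Z_v^2/w^2\le Z_a^2+Z_b^2+2Z_aZ_b-\tfrac23(Z_a^3Z_b+Z_aZ_b^3)-\tfrac89Z_a^2Z_b^2 .$$
Hence $\nu_v\le w^2(3\alpha+3\alpha'+2xy-8\alpha\alpha')$. Combining this with (3),
$$\frac{3wm_v-\nu_v}{w^2}\ge(x-\alpha)(3-4\alpha'-y)+(y-\alpha')(3-4\alpha-x).$$
The right side is nonnegative by (2), which proves the first inequality.

For the second, put $u=\sqrt{xy}\ge\theta\sqrt{m_am_b}$. By (2) and (3),
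$$\frac{m_v}w\ge\max\Big(2u-2u^2,\ \frac{4u}3\Big)\ge\frac{2u}{1+3u/2},$$
where the last step uses the first term for $u\le1/3$ and the second for $u\ge1/3$. With $R_v=w/m_v$ and $\mu=1/(2w\theta)$, this yields
$$R_v\le1+\mu\sqrt{R_aR_b},$$
and $R=1$ at the leaves.

For real $h\ge0$ let $U(h)=(\mu^{h+1}-1)/(\mu-1)$, or $U(h)=h+1$ if $\mu=1$. This function is increasing and log-concave, with $U(0)=1$ and $U(h)=1+\mu U(h-1)$. Let $2^{h_v}$ be the number of leaves below $v$. By the arithmetic–geometric mean inequality, $(h_a+h_b)/2\le h_v-1$. So, by induction,
$$R_v\le1+\mu\sqrt{U(h_a)U(h_b)}\le1+\mu U(h_v-1)=U(h_v)\le U(H).$$
If $g\ge\lambda_0$, then $\mu=\kappa$ and $U(H)=V$. Otherwise $\mu=\sqrt\kappa<1$, and $U(H)\le\sum_{j\le H}\kappa^{\lfloor j/2\rfloor}\le2V$. □

**Corollary 3.3.** *For $K$ and $v$ as in Theorem 3.2, the learned sequence $Y$ of $K$ satisfies $r(Y,v)\ge17\rho/t^2$ with probability at least $1-2e^{-N\rho^2}$.*

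**Proof of Corollary 3.3:** Write $m=m_v$, so that $m\ge 5000\rho^2/t^4$. At each site, both $Z_v\chi(v)$ and $Z_v^2$ have variance at most $3m$, and $Z_v^2$ has mean at most $3m$. By Bernstein's inequality, $\langle Z_v,\chi(v)\rangle\ge m/2$ and $\|Z_v\|^2\le4m$, except with probability at most $2e^{-Nm/30}$. Since $\rho\le2\sqrt m$, we then have $r(Y,v)\ge\sqrt m/4\ge17\rho/t^2$. □

## 4. General outline of the algorithm LINK-MERGE

The algorithm maintains a partition of $X$ into *components*. The record of a component $A$ consists of an unrooted binary tree $T_A$ on $A$, a list of *stored sequences*, and a list of *links*.

Each merge creates one link. A link starts as an oriented edge. Later merges may subdivide it into a path, and each subdividing node has a recorded *position*. Positions decrease along the path.

A link $\beta$ carries two stored sequences $P,Q$ and two numbers $p,q$. The sequences $P$ and $Q$ come from the components at its initial and final ends. The numbers $p$ and $q$ estimate their correlations with the true sequence at the opposite end. The *score* and the *position* of a sequence $Y$ on $\beta$ are
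$$s_\beta(Y)=\min\left\{\sqrt{\frac{[Y,P]\,[Y,Q]}{[P,Q]}},\ \frac{[Y,P]}p,\ \frac{[Y,Q]}q\right\},\qquad \varphi_\beta(Y)=\frac{[Y,P]}{[Y,Q]}.\tag{4}$$
A singleton $\{\ell\}$ stores $\chi(\ell)$. It has one *trivial link*, consisting of the vertex $\ell$, with score $s(Y)=[Y,\chi(\ell)]$.

For an ordered pair $(A,B)$ of distinct components we define the following.

- $(Y_{AB},\beta_{AB})$ maximizes $s_\beta(Y)$ over stored sequences $Y$ of $A$ and links $\beta$ of $B$. The maximum is $p_{AB}$.
- $e_{AB}$ is the edge of $T_B$ on $\beta_{AB}$ into which the position $\varphi_{\beta_{AB}}(Y_{AB})$ falls, when it is compared with the recorded positions.
- $Z_{AB}$ is the learned sequence of $T_A$, rooted at a new node on $e_{BA}$. If $A=\{\ell\}$, it is $\chi(\ell)$.
- $z_{AB}=s_{\beta_{AB}}(Z_{AB})$ and $\hat\theta_{AB}=p_{AB}\,p_{BA}/[Y_{AB},Y_{BA}]$.

The pair is *visible* if $p_{AB},p_{BA}\ge2\rho$. It is *admissible* if it is visible and
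$$\hat\theta_{AB}\ge t/2,\qquad z_{AB}\ge12\rho/t.$$

---

**Algorithm LINK-MERGE**

INPUT: the sequences at the leaves, and the parameters $t,w,\rho$.
OUTPUT: a forest on $X$.

1. Make each taxon a component.
2. While an admissible pair exists:
   - (a) Choose an admissible pair $(A,B)$ with $\hat\theta_{AB}$ largest.
   - (b) Subdivide $e_{BA}$ in $T_A$ and $e_{AB}$ in $T_B$. At each new node, record the position that selected the edge. For a singleton, use its leaf instead.
   - (c) Join the two nodes by a link from $A$ to $B$, with $(P,Q,p,q)=(Z_{AB},Y_{BA},z_{AB},p_{BA})$.
   - (d) Replace $A$ and $B$ by $A\cup B$. Keep their stored sequences and nontrivial links, and add $Z_{AB}$ and the new link.
3. Return the trees $T_A$.

---

To make the algorithm well defined on every input, a quotient with denominator zero is taken to be zero, and a position equal to a recorded one is placed after it. The pair $(A,B)$, and the link and sequence created by merging it, are labeled $(\min A,\min B)$. The sequence of leaf $\ell$ is labeled $(\ell,\ell)$. All other ties are broken lexicographically by these labels.

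Our results follow. The proofs are in Sections 7 and 8. In the first two theorems we assume $0<\xi<1$ and
$$N\ \ge\ C\,e^{36g}\,\frac{V^2}{f^2}\,\log\frac n\xi,\tag{5}$$
where $C$ is a sufficiently large absolute constant.

**Theorem 4.1.** *Suppose every edge of $T$ has length at least $f$. With probability at least $1-\xi$, the components returned by LINK-MERGE have vertex-disjoint spans, each returned tree is the topology induced by $T$ on its leaves, and each clade whose edges have length at most $g$ lies in a single span.*

**Theorem 4.2.** *If $f\le L(e)\le g$ for every edge $e$, then LINK-MERGE returns the topology of $T$ with probability at least $1-\xi$.*

**Theorem 4.3.** *On every input, LINK-MERGE can be run in $O(n^2(N+\log n))$ arithmetic operations. Under (5) this is $O(n^2N)$.*

**Theorem 4.4.** *Let $\xi\le1/4$. Suppose an estimator recovers, from $N$ sites and with probability at least $1-\xi$, the topology of every binary tree on $X$ with edge lengths in $[f,g]$. Then for every integer $h\ge0$ with $2^{h+2}\le n$,*
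$$N\ \ge\ \frac{(1-\theta)^4}{256}\,\frac{V_h^2}{f^2}\,\log\frac{\lfloor n/2^{h+2}\rfloor}{2\xi}.$$

Let $N^*$ be the least $N$ for which such an estimator exists.

**Corollary 4.5.** *Let $0<g_0\le g\le g_1$ and $\xi\le1/4$. If $g\le\lambda_0$ or $\xi\le1/n$, then*
$$N^*\ \asymp\ \frac{V^2}{f^2}\log\frac n\xi\ \asymp\ \frac{n^{2\max(g/\lambda_0-1,\,0)}}{f^2}\,\min\Big(\log n,\frac1{|g-\lambda_0|}\Big)^2\log\frac n\xi,$$
*with constants depending only on $g_0$ and $g_1$. In the remaining case $N^*$ lies between constant multiples of $f^{-2}V^2\log(1/\xi)$ and $f^{-2}V^2\log(n/\xi)$.*

For comparison, Theorem 4.5 of [10] concerns edge lengths in an interval $[6\epsilon_0,\lambda_0-3\epsilon_0]$, and it leaves the dependence on $\epsilon_0$ implicit. On that class Theorem 4.2 needs $O(\epsilon_0^{-4}\log(n/\xi))$ sites, which is optimal for $\epsilon_0\ge1/\log n$.

## 5. An independence toolkit for subtrees chosen from the data

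The trees $T_A$ depend on the data, so the sites of a learned sequence are not independent. There are also too many possible trees for a union bound. We deal with both problems by comparing the actual run with runs on single clades.

For a clade $K$, the *run on $K$* is LINK-MERGE applied to the leaves of $K$ alone, with the same values of $t,w,\rho$. These runs are used only in the analysis, and we never need them to be correct.

Let $\mathcal S(K)$ be the list consisting of the true sequence at the root of $K$, followed by the learned sequences of all rootings of all trees $T_A$ that occur in the run on $K$. We order it by a fixed rule depending only on these labeled trees, and pad it with zero vectors to length $4n^2$.

**Lemma 5.1.** *Suppose that, at some stage of the run on $X$, no component has leaves both inside and outside the clade $K$. Let $A$ be a component inside $K$. Then the stored sequences of $A$, and the learned sequences of all rootings of $T_A$, belong to $\mathcal S(K)$.*

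**Proof of Lemma 5.1:** Components only grow, so each merge so far took place entirely inside or entirely outside $K$. The admissibility of a pair, its priority and the result of merging it depend only on the two records involved. A pair inside $K$ that comes first among all admissible pairs also comes first among those inside $K$. By induction, the merges made inside $K$ are an initial segment of the run on $K$, and they produce the same records. Finally, each stored sequence of $A$ is a learned sequence of a component contained in $A$. □

**Lemma 5.2.** *Let $K,K'$ be vertex-disjoint clades with roots $u,v$. Let $Y$ and $Y'$ be the entries of $\mathcal S(K)$ and $\mathcal S(K')$ at two fixed indices. With probability at least $1-2e^{-N\delta^2/8}$,*
$$\big|\,[Y,Y']-r(Y,u)\,\theta_{uv}\,r(Y',v)\,\big|\le\delta.\tag{6}$$

**Proof of Lemma 5.2:** Suppose we permute the sites, or change the sign of one site at all leaves. Since $\Phi$ is odd and acts site by site, the learned sequence of any fixed tree is transformed in the same way. All inner products are unchanged, and hence so are all decisions of the algorithm. Therefore every learned entry of $\mathcal S(K)$ is transformed in the same way as the input.

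Apply this with the signs $\chi(u)$. It shows that $W=\chi(u)Y$ is a function of the $\eta_e$ with $e$ in $K$, and that this function commutes with permutations of the sites. The same is trivially true when $Y=\chi(u)$ or $Y=0$. So the coordinates of $W$ are exchangeable. The same holds for $W'=\chi(v)Y'$ and $K'$.

Put $\eta=\chi(u)\chi(v)$. The vectors $W,W',\eta$ depend on disjoint sets of edges and are independent. Moreover,
$$\langle Y,Y'\rangle=\frac1N\sum_iW_iW'_i\eta_i.$$
We may replace $W'$ by $W'\circ\pi$, for an independent uniform permutation $\pi$, without changing the joint law. Now condition on $W$ and $W'$, and let
$$S=\frac1N\sum_iW_iW'_{\pi(i)}\eta_i,\qquad \zeta=W_IW'_J\eta_1,$$
where $I,J$ are independent uniform indices. Then $\mathbb E\zeta=\langle Y,\chi(u)\rangle\,\theta_{uv}\,\langle Y',\chi(v)\rangle$. By (1), $\mathbb E\zeta^2\le1$ and $|\zeta|\le\rho^{-2}$.

Apply Theorem 2.1 to $F_i(j)=\mathbb E\exp(\lambda W_iW'_j\eta_i/2)$. Then use Jensen's inequality on $F_i(j)^2$, and the arithmetic–geometric mean inequality on the product over $i$. For $|\lambda|\le\rho^2$ we get
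$$\mathbb E\,e^{\lambda NS/2}\le\big(\mathbb E\,e^{\lambda\zeta}\big)^{N/2}\le\exp\Big(\frac N2\big(\lambda\,\mathbb E\zeta+\lambda^2\big)\Big),$$
because $e^x\le1+x+x^2$ for $|x|\le1$. Markov's inequality with $\lambda=\pm\delta/2$ gives $\mathbb P(|S-\mathbb E\zeta|>\delta)\le2e^{-N\delta^2/8}$. Passing to absolute values gives (6). □

**Condition 5.3** $(\star)$. *Inequality (6) holds for all vertex-disjoint clades $K,K'$ and all $Y\in\mathcal S(K)$, $Y'\in\mathcal S(K')$. The conclusion of Corollary 3.3 holds for every clade whose edges have length at most $g$.*

**Corollary 5.4.** *Under (5), condition $(\star)$ holds with probability at least $1-\xi$.*

**Proof of Corollary 5.4:** The failure probability is at most $2\big((16n^3)^2+4n\big)e^{-N\delta^2/8}$. Since $w^2\ge\theta^2/2$, we have $\delta^{-2}=O(e^{36g}V^2/f^2)$. □

## 6. Connecting two components

In this section we assume $(\star)$, and that all edges have length at least $f$. The arguments are deterministic. We also assume the three invariants below, which are proved in Section 7.

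**I1.** The spans of the components are vertex-disjoint. Each $T_A$ is the span of $A$ with its vertices of degree two suppressed. In particular, each link corresponds to a path in $T$.

**I2.** Let a nontrivial link run from $a$ to $b$, with data $(P,Q,p,q)$. Let $K_a$ be the clade rooted at $a$ that does not contain $b$, and define $K_b$ symmetrically. Then $P\in\mathcal S(K_a)$ and $Q\in\mathcal S(K_b)$. For $x$ on the link, put
$$P_x=r(P,a)\,\theta_{ax},\qquad Q_x=r(Q,b)\,\theta_{bx}.$$
Then $P_b,Q_a\ge\rho$, $\ p=P_be^{\pm2\epsilon}$ and $q=Q_ae^{\pm2\epsilon}$. The position recorded at a subdividing node $x$ is $(P_x/Q_x)e^{\pm3\epsilon}$.

**I3.** For every exit $x$ of a component, some stored sequence $Y$ of that component has $r(Y,x)\ge9\rho/t$.

The *facing vertices* of two components are the endpoints of the path in $T$ that joins their spans.

A difficulty with (4) is that $Y$ may connect to the inside of the subtree from which $P$ was learned. Then $(\star)$ says nothing about $[Y,P]$. The minimum in (4) makes this harmless, since in that case $(\star)$ does control $[Y,Q]$.

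**Lemma 6.1.** *Let $A,B$ be components with facing vertices $y,x$ respectively. Let $Y$ be a stored sequence of $A$, or the learned sequence of a rooting of $T_A$. Put $s=r(Y,y)\,\theta_{yx}$.*

*(a) If $s<\rho$, then $s_\beta(Y)<2\rho$ for every link $\beta$ of $B$.*

*(b) If $s\ge\rho$, then the unique link $\beta$ of $B$ containing $x$ has $s_\beta(Y)=se^{\pm2\epsilon}$, and every other link of $B$ has a smaller score. If $\beta$ is nontrivial, then $\varphi_\beta(Y)=(P_x/Q_x)e^{\pm3\epsilon}$, and this position selects the edge of $T_B$ containing $x$.*

**Proof of Lemma 6.1:** Let $K$ be the clade rooted at $y$ that does not contain $x$. By I1, the edge deleted to form $K$ lies in no span. So $K$ is disjoint from the span of $B$, and $Y\in\mathcal S(K)$ by Lemma 5.1. If $B=\{x\}$, then (6) gives $|[Y,\chi(x)]-s|\le\delta\le\epsilon\rho$, and both claims follow.

Otherwise $x$ has degree two in the span of $B$. The links partition the edges of $T_B$, so $x$ lies on exactly one link and is interior to it.

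Consider any link $\beta$ of $B$, running from $a$ to $b$. Let $z$ be its vertex nearest to $x$, and put $u=s\,\theta_{xz}$. Every vertex of $K$ also has $z$ as its nearest vertex on $\beta$. Hence $K$ is disjoint from $K_a$ if $z\ne a$, and from $K_b$ if $z\ne b$. As $P_z,Q_z\ge\rho$, inequality (6) gives
$$\Big|\frac{[Y,P]}{P_z}-u\Big|\le\epsilon\rho\ \text{ if }z\ne a,\qquad\Big|\frac{[Y,Q]}{Q_z}-u\Big|\le\epsilon\rho\ \text{ if }z\ne b,\qquad\Big|\frac{[P,Q]}{P_zQ_z}-1\Big|\le\epsilon.\tag{7}$$
Bound the score by the first term of (4) if $z$ is interior, by the second if $z=b$, and by the third if $z=a$. In each case
$$s_\beta(Y)\le(u+\epsilon\rho)\,e^{2\epsilon}.\tag{8}$$
Since $u\le s$ and $\epsilon\le1/20$, this proves (a).

Now let $s\ge\rho$. If $x$ is not on $\beta$, then $u\le se^{-2f}$. Using $f=20\epsilon\le1$ in (8), we get
$$s_\beta(Y)\le s(e^{-2f}+\epsilon)e^{2\epsilon}\le se^{-2f+10\epsilon}=se^{-30\epsilon}.$$

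If $x$ is on $\beta$, then $z=x$ and $u=s$. By (7), $[Y,P]$ and $[Y,Q]$ equal $sP_x$ and $sQ_x$ up to relative error $\epsilon$. So the first term of (4) is $se^{\pm2\epsilon}$. Since $P_x\ge e^{2f}P_b$, the second term is at least $s(1-\epsilon)e^{2f-2\epsilon}\ge s$, and likewise the third. Thus $s_\beta(Y)=se^{\pm2\epsilon}$. In particular, the errors in $p$ and $q$ do not accumulate from one link to the next.

The same estimates give $\varphi_\beta(Y)=(P_x/Q_x)e^{\pm3\epsilon}$. The ratio $P_x/Q_x$ decreases by a factor of at least $e^{4f}=e^{80\epsilon}$ across each edge of $T$ on the link. Therefore every comparison with a recorded position is correct. □

**Lemma 6.2.** *Let $A,B$ be components with facing vertices $a,b$. If $\theta_{ab}\ge t/3$, the pair is visible. If the pair is visible, then the following hold, and they also hold with the roles of $A$ and $B$ exchanged.*

*(i) $r(Y_{AB},a)\,\theta_{ab}\ge\rho$ and $p_{AB}=r(Y_{AB},a)\,\theta_{ab}\,e^{\pm2\epsilon}$.*

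*(ii) The link $\beta_{AB}$ contains $b$. If $|B|>1$, then so does $e_{AB}$, and the position that selects it has the accuracy required in I2.*

*(iii) $\hat\theta_{AB}=\theta_{ab}e^{\pm6\epsilon}$.*

*(iv) $Z_{AB}$ is the learned sequence of $T_A$ rooted at $a$. Put $z^*=r(Z_{AB},a)\,\theta_{ab}$. If $z^*\ge\rho$ or $z_{AB}\ge2\rho$, then $z_{AB}=z^*e^{\pm2\epsilon}$.*

**Proof of Lemma 6.2:** If $\theta_{ab}\ge t/3$, then I3 provides a stored sequence $Y$ of $A$ with $r(Y,a)\,\theta_{ab}\ge3\rho$. By Lemma 6.1(b), $p_{AB}\ge3\rho e^{-2\epsilon}\ge2\rho$. The same argument applies to $p_{BA}$.

Suppose the pair is visible. Then Lemma 6.1(a) forces $r(Y_{AB},a)\,\theta_{ab}\ge\rho$, and Lemma 6.1(b) gives (i) and (ii).

By (i), the product $r(Y_{AB},a)\,\theta_{ab}\,r(Y_{BA},b)$ is at least $\rho^2$. By Lemma 5.1 and (6), $[Y_{AB},Y_{BA}]$ equals this product up to relative error $\epsilon$. Together with (i), this gives (iii).

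Finally, (iv) follows from (ii) and from Lemma 6.1 applied to $Z_{AB}$. □

## 7. Correctness, stopping criteria and running time

**Lemma 7.1.** *Suppose $(\star)$ holds and all edges have length at least $f$. Then I1, I2 and I3 hold throughout the run on $X$.*

**Proof of Lemma 7.1:** They hold initially, since $r(\chi(\ell),\ell)=1\ge9\rho/t$. Suppose they hold when the pair $(A,B)$ is chosen, and let $a,b$ be its facing vertices. Admissibility and Lemma 6.2 give
$$\theta_{ab}\ge\tfrac t2\,e^{-6\epsilon}\ge\tfrac t3,\qquad r(Z_{AB},a)\,\theta_{ab}\ge\tfrac{12\rho}t\,e^{-2\epsilon}\ge\tfrac{10\rho}t.\tag{9}$$

We claim that the path from $a$ to $b$ meets no third span. Otherwise, let $x$ be its first vertex in such a span, belonging to a component $D$. The facing vertices of $A$ and $D$ are $a$ and $x$, and $\theta_{ax}\ge e^{40\epsilon}\theta_{ab}$. By Lemma 6.2, the pair $(A,D)$ is visible and $Z_{AD}=Z_{AB}$. The same lemma then gives
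$$\hat\theta_{AD}\ge e^{28\epsilon}\,\hat\theta_{AB},\qquad z_{AD}\ge e^{36\epsilon}\,z_{AB}.$$
So $(A,D)$ is admissible and has higher priority than $(A,B)$, a contradiction.

The span of $A\cup B$ is therefore disjoint from the other spans. By Lemma 6.2(ii), the new link is attached at the correct places. This proves I1.

The new link satisfies I2 by Lemma 5.1, by (9) and by Lemma 6.2(i),(iv). The newly recorded positions satisfy I2 by Lemma 6.2(ii). The other data of the old links are unchanged.

An exit of $A\cup B$ is an exit of $A$, an exit of $B$, or an interior vertex $x$ of the new link. Only the last case needs checking for I3. Apply (6) to $Z_{AB}\in\mathcal S(K_a)$ and to $\chi(x)$, which is in the list of the clade rooted at $x$ that does not contain $a$. By (9),
$$r(Z_{AB},x)\ge r(Z_{AB},a)\,\theta_{ax}-\delta\ge10\rho/t-\delta\ge9\rho/t.$$
This proves I3. □

**Lemma 7.2.** *Under the hypotheses of Lemma 7.1, let $K$ be a clade, or the whole of $T$ rooted at an internal vertex. Suppose the edges of $K$ have length at most $g$. Then $K$ lies in a single span when the algorithm stops.*

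**Proof of Lemma 7.2:** Call an edge *free* if it lies in no span. By I1, a connected subtree with no free edge lies in a single span. It is thus enough to show that if $K$ has a free edge, then an admissible pair exists.

Choose a free edge $(u,a)$ of $K$ whose lower endpoint $a$ is as many edges from the root as possible. The clade below $a$ has no free edge, and no span leaves it. So it is exactly the span of a component $A$.

If $u$ lies in the span of a component $B$, put $b=u$. Otherwise all edges at $u$ are free. In that case let $b$ be another child of $u$. By the choice of $a$, the clade below $b$ is also the span of a component $B$.

In both cases $a,b$ are the facing vertices of $A,B$, and $\theta_{ab}\ge\theta^2=t$. By Lemma 6.2 the pair is visible, and $\hat\theta_{AB}\ge te^{-6\epsilon}\ge t/2$.

Furthermore, $Z_{AB}$ is the learned sequence of the true clade below $a$, regardless of the order in which $A$ was assembled. By $(\star)$, $r(Z_{AB},a)\,\theta_{ab}\ge17\rho/t$. Hence $z_{AB}\ge17e^{-2\epsilon}\rho/t\ge12\rho/t$, and $(A,B)$ is admissible. □

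**Proof of Theorems 4.1 and 4.2:** By Corollary 5.4, condition $(\star)$ holds with probability at least $1-\xi$. Lemma 7.1 then shows that the spans are disjoint and the returned trees are correct. Lemma 7.2, applied to clades, completes the proof of Theorem 4.1. Applied to $T$, it proves Theorem 4.2. □

**Proof of Theorem 4.3:** There are fewer than $2n$ stored sequences. We keep a table of their inner products, at total cost $O(n^2N)$. The score of a stored sequence on a link can then be computed in constant time. The initial pairs are evaluated from this table.

Suppose $M=A\cup B$ has just been formed. Two passes over $T_M$ compute the values of Definition 3.1 in both directions along every edge. This gives the learned sequences of all rootings of $T_M$ in time $O(nN)$.

Only pairs involving $M$ need to be evaluated. Let $D$ be another component.

- The number $p_{MD}$ is the maximum of $p_{AD}$, $p_{BD}$ and the scores of the new stored sequence on the links of $D$.
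- The number $p_{DM}$ is the maximum of $p_{DA}$, $p_{DB}$ and the scores of the stored sequences of $D$ on the new link. Values that came from a discarded trivial link are omitted.

Over all $D$, these maxima and their maximizers cost $O(n)$. For each $D$, the edges $e_{MD}$ and $e_{DM}$ are found by binary search. Then $z_{MD}$ and $z_{DM}$ each need at most two further inner products, at cost $O(N)$.

We keep the admissible pairs in a heap, and discard obsolete pairs when they reach the top. The heap receives $O(n^2)$ entries in all. As there are fewer than $n$ merges, the total cost is $O(n^2(N+\log n))$. □

## 8. A matching lower bound

The first lemma is a standard estimate from the theory of reconstruction on trees (compare [7, 14]). We include a proof because we need it uniformly in $g$.

**Lemma 8.1.** *Consider one site on the complete rooted binary tree of height $h$, with all edges of length $g$. Let $B_h$ be the conditional mean of the root state given the leaf states. Then $\mathbb EB_h^2\le4/V_h$.*

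**Proof of Lemma 8.1:** Put $x_h=\mathbb EB_h^2$, so that $x_0=1$. For $h\ge1$, let $a$ and $b$ be the conditional means of the root state given the leaves of the left and right halves. Each is distributed as $\theta B_{h-1}$.

The leaf states have density $1+ab$ with respect to the product of the laws of the two halves, and $B_h=(a+b)/(1+ab)$. Under the product law, $a$ and $b$ are independent and symmetric. Averaging over the sign of $b$ gives
$$x_h=\mathbb E_\otimes\frac{(a+b)^2}{1+ab}=\mathbb E_\otimes\frac{a^2+b^2-2a^2b^2}{1-a^2b^2}\le\mathbb E_\otimes\big(a^2+b^2-a^2b^2\big).$$
The inequality reduces to $a^2b^2(1-a^2)(1-b^2)\ge0$. Thus $x_h\le2y-y^2$ with $y=\theta^2x_{h-1}$, and so $1/x_h\ge\kappa/x_{h-1}+1/4$. By induction, $1/x_h\ge V_h/4$. □

Let $G$ be the following tree with $k=2^{h+2}$ leaves. Take a quartet $12|34$ with middle edge of length $f$ and four outer edges of length $g$, and root a copy of the tree of Lemma 8.1 at each of its four ends. Let $G'$ be the tree with the same four subtrees arranged as $13|24$.

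Write $\Delta(\mathbb P'\|\mathbb P)=\mathbb E_{\mathbb P}(d\mathbb P'/d\mathbb P-1)^2$ for the chi-square divergence. The next lemma shows that the difference between $G$ and $G'$ can be seen only through two subtrees at once. This is why our exponent is twice that of the lower bound in [11]. The factor $f^2$ is known from the four-leaf case [19].

**Lemma 8.2.** *The one-site leaf distributions of $G$ and $G'$ satisfy*
$$\Delta(\mathbb P_{G'}\|\mathbb P_G)\le\Delta_h:=\frac{256f^2}{(1-\theta)^4V_h^2}.$$

**Proof of Lemma 8.2:** Let $\sigma_i$ be the state at the end of the middle edge to which subtree $i$ is attached. Let $y_i$ be its conditional mean given the leaves of that subtree. Then $|y_i|\le\theta$, and $\mathbb Ey_i^2\le4/V_h$ by Lemma 8.1.

With respect to the product of the laws of the four subtrees, $\mathbb P_G$ has density
$$D=\mathbb E_\sigma\prod_{i=1}^4(1+y_i\sigma_i)=1+y_1y_2+y_3y_4+e^{-2f}(y_1+y_2)(y_3+y_4)+y_1y_2y_3y_4 .$$
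The first expression shows that $D\ge(1-\theta)^4$. The density $D'$ of $\mathbb P_{G'}$ is obtained by exchanging $y_2$ and $y_3$, so
$$D-D'=(1-e^{-2f})(y_1-y_4)(y_2-y_3).$$
Under the product law the $y_i$ are independent and centered. Therefore
$$\Delta(\mathbb P_{G'}\|\mathbb P_G)=\mathbb E_\otimes\frac{(D-D')^2}D\le\frac{(2f)^2\,(8/V_h)^2}{(1-\theta)^4}=\Delta_h.\qquad\square$$

**Proof of Theorem 4.4:** Let $J=\lfloor n/k\rfloor$. We build a binary tree $T_0$ with $n$ leaves that contains $J$ edge-disjoint copies of $G$. Start with one copy. To add another, identify one of its leaves with a leaf of the current tree, and attach a new pendant edge at that vertex. This adds $k-1$ leaves. After placing $J$ copies, split leaves into cherries until there are $n$ leaves. Give all additional edges length $g$.

For $1\le j\le J$, let $T_j$ be $T_0$ with its $j$th copy of $G$ replaced by $G'$. The topologies $T_0,\dots,T_J$ are distinct, and all their edge lengths lie in $[f,g]$. Let $\mathbb P_j$ be the law of $N$ sites at the leaves of $T_j$.

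Given the states at the $k$ leaves of the $j$th copy, the observed states have the same conditional law under $T_0$ and $T_j$. By the data processing inequality, Lemma 8.2 and the independence of the sites,
$$1+\Delta(\mathbb P_j\|\mathbb P_0)\le(1+\Delta_h)^N\le e^{N\Delta_h}.$$

Let $E_j$ be the event that the estimator returns $T_j$. These events are disjoint, so $\mathbb P_0(E_j)\le\xi/J$ for some $j\ge1$. For this $j$, the Cauchy–Schwarz inequality gives
$$\tfrac12\le(1-\xi)^2\le\mathbb P_j(E_j)^2\le\mathbb P_0(E_j)\,e^{N\Delta_h}\le\frac\xi J\,e^{N\Delta_h}.$$
Taking logarithms proves the theorem. □

**Proof of Corollary 4.5:** The upper bound is Theorem 4.2. The expression for $V$ comes from summing the geometric series and using $\kappa^H\asymp n^{g/\lambda_0-1}$.

For the lower bound, first take $h=\lfloor\log_2n\rfloor-2$ in Theorem 4.4. Since $V\le(1+\kappa)^3V_h$, we get $N^*=\Omega(f^{-2}V^2\log(1/\xi))$. If $\xi\le1/n$, then $\log(1/\xi)\ge\frac12\log(n/\xi)$, as required.

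If $g\le\lambda_0$, take $h=\lfloor H/2\rfloor-1$ instead. The terms $\kappa^j$ are nonincreasing, so $V_h\ge\frac{h+1}{H+1}V\ge V/4$. Also $\lfloor n/2^{h+2}\rfloor\ge\max(1,\sqrt n/6)$. So the logarithm in Theorem 4.4 is $\Omega(\log(n/\xi))$. □

## 9. Final remarks

One gap remains in the order of $N^*$. For fixed $g>\lambda_0$ and constant failure probability, our bounds differ by a factor $\log n$. We have made no attempt to optimize $C$ or the factor $e^{36g}$ in (5).

The forest guarantee of Theorem 4.1 allows arbitrarily long edges, so one may choose $g$ to suit the available sequence length, as proposed in [10]. Unlike the partial reconstruction statements of [3, 9, 10], it assumes that no edge is shorter than $f$.

Brown and Truszkowski [1] obtain subquadratic time below the transition by locality-sensitive hashing. We do not improve on their running time, and we do not know whether it can be combined with the optimal sequence length for arbitrary real edge lengths.

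As observed in Appendix B of [10], a group-based model whose group maps onto $\mathbb Z_2$ projects to a CFN model. Theorems 4.1–4.3 therefore apply to the Jukes–Cantor and Kimura models, with edge lengths measured after the projection. The lower bound is proved only for the CFN model. For larger alphabets the threshold itself can differ [12].
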